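\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Bn}{\mathbb B_n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title[Weighted Bergman Estimates]{Sharp Lower Bounds on the Ball and a
Two--Weight Theorem on the Disc for Bergman Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the weighted $L^p$ norms of the Bergman projection, the Berezin
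transform and related operators on the unit ball dominate the power $1/p$ of
the B\'ekoll\'e--Bonami constant, and that this power is optimal. On the disc
we determine the norm of the Bergman projection up to constants, for every
$1<p<\infty$ and every pair of weights.
\end{abstract}

\maketitle

\section{Introduction and main results}

Write $dv_b=c_b(1-|z|^2)^b\,dV$ for the standard weighted measures on the unit
ball $\Bn$, and $z\bar w$ for the inner product of $\mathbb C^n$. For $a+b>-1$ let
\[
S_{a,b}f(z)=(1-|z|^2)^a\int_{\Bn}\frac{f(w)\,dv_b(w)}{(1-z\bar w)^{n+1+a+b}},
\]
and let $S_{a,b}^+$ be the operator with the absolute value of this kernel.
Thus $S_{0,b}$ is the Bergman projection and $S^+_{n+1+b,b}$ is the Berezin
transform. The main theorem of Rahm, Tchoundja and Wick \cite{RTW} bounds the
norms of these operators on $L^p_b(u)=L^p(u\,dv_b)$ by the B\'ekoll\'e--Bonami
characteristic $[u]$:
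\begin{equation}\label{rtw}
[u]^{\frac1{2p}}\lesssim\|S_{a,b}\|\le\|S^+_{a,b}\|
\lesssim[u]^{\max\{1,\frac1{p-1}\}}.
\end{equation}
Our aim is to find the optimal lower bound in every dimension, and to replace
\eqref{rtw} by an equivalence on the disc.

We work with two arbitrary finite positive Borel measures $\sigma,\omega$ on
$\Bn$. Fix $1<p<\infty$ and $s>n$, and put
\[
K(z,w)=(1-z\bar w)^{-s},\qquad K\mu=\int K(\cdot,w)\,d\mu(w),\qquad
K^+\mu=\int|K(\cdot,w)|\,d\mu(w).
\]
Let $\cN$ be the norm of $f\mapsto K(f\sigma)$ from $L^p(\sigma)$ to
$L^p(\omega)$. The \emph{tents} are $T_0=\Bn$ and
$T_\zeta=\{w\in\Bn:|1-w\bar\zeta/|\zeta||<1-|\zeta|\}$, with size
$\ell(T_\zeta)=1-|\zeta|$. When $n=1$ we use in their place the Carleson
\emph{boxes}
\[
S(I)=\{re^{it}:e^{it}\in I,\ 0<1-r\le|I|\},\qquad \ell(S(I))=|I|,
\]
where $I$ is a half--open arc and $|\T|=1$. With $R$ ranging over tents, set
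\[
\cA=\sup_R\frac{\omega(R)^{1/p}\sigma(R)^{1/p'}}{\ell(R)^s},
\]
\[
\cT=\sup_R\frac{\|\one_RK(\one_R\sigma)\|_{L^p(\omega)}}{\sigma(R)^{1/p}},\qquad
\cT^*=\sup_R\frac{\|\one_RK(\one_R\omega)\|_{L^{p'}(\sigma)}}{\omega(R)^{1/p'}}.
\]
We need one more constant, $\cM$. If $p=2$, then $\cM=\cA$. If $p<2$, it is the
least constant such that, for all tents $R$,
\begin{equation}\label{M}
\int_R\ \sup_{Q:\,z\in Q\subset R}
\Big(\frac{\sigma(Q)\,\omega(Q)}{\ell(Q)^{2s}}\Big)^{q}d\omega(z)
\le\cM^{2q}\sigma(R),\qquad q=\frac p{2-p},
\end{equation}
where $Q$ also ranges over tents. If $p>2$, it is defined in the same way with
$(p',\omega,\sigma)$ in place of $(p,\sigma,\omega)$. Implied constants never
depend on the measures or weights.

\begin{theorem}\label{main}
Let $1<p<\infty$ and $s>n$, and let $\sigma,\omega$ be finite positive Borel
measures on $\Bn$.
\begin{itemize}
\item[(i)] In every dimension, $\cA\le\cM\lesssim\cN$.
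\item[(ii)] If $n=1$ and $s$ is not an odd integer, then
$\cN\simeq\cM+\cT+\cT^*$.
\end{itemize}
\end{theorem}

To return to one weight, take
\begin{equation}\label{dict}
s=n+1+a+b,\qquad d\sigma=u^{1-p'}dv_b,\qquad d\omega=(1-|z|^2)^{pa}u\,dv_b.
\end{equation}
Then $\cN=\|S_{a,b}\|$, and we set $[u]=\cA^p$. The characteristic in
\cite{RTW} is comparable to $\cA^p$ when $b>-1$ and to $\cA^{p'}$ when
$b\le-1$, so both cases of their theorem take the form \eqref{rtw}. If one of
the measures in \eqref{dict} is infinite, then (i) applied to finite
restrictions gives $\cN=\cA=\infty$. Theorem \ref{main} and Section \ref{sharp}
therefore yield:

\begin{theorem}\label{onewt}
Let $n\ge1$, $a+b>-1$ and $1<p<\infty$. For every weight $u$,
\[
[u]^{\frac1p}\lesssim\|S_{a,b}:L^p_b(u)\to L^p_b(u)\|
\le\|S^+_{a,b}:L^p_b(u)\to L^p_b(u)\|,
\]
and the exponent $1/p$ cannot be increased for either operator. If $n=1$,
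$[u]<\infty$ and $a+b$ is not an odd integer, then
$\|S_{a,b}\|\simeq\cM+\cT+\cT^*$.
\end{theorem}

The case $n=1$, $s=2$ settles the two--weight problem for the Bergman
projection $P=S_{0,0}$ of the disc.

\begin{theorem}
Let $\sigma,\omega$ be integrable weights on $\D$. Then $P(\sigma\,\cdot)$ is
bounded from $L^p(\sigma)$ to $L^p(\omega)$ if and only if
$\cM+\cT+\cT^*<\infty$. For $p=2$ this says that, uniformly over boxes $R$,
\[
\sigma(R)\omega(R)\le C\ell(R)^4,\quad
\int_R|P(\sigma\one_R)|^2\omega\le C\sigma(R),\quad
\int_R|P(\omega\one_R)|^2\sigma\le C\omega(R).
\]
\end{theorem}

The one--weight theory begins with B\'ekoll\'e and Bonami \cite{BB}. The sharp
upper bound in one variable is due to Pott and Reguera \cite{PR}. Later work
includes bounds on pseudoconvex domains \cite{HWW}, mixed $B_2$--$B_\infty$
bounds \cite{APR,Br} and weak--type bounds \cite{CNSW}. The closest two--weight
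result is that of Aleman, Pott and Reguera \cite{APR}. They characterize the
inequality for the positive operator $P^+=S_{0,0}^+$ by testing conditions, and
they show that $P$ and $P^+$ are bounded together when $p=2$ and both weights are
squared moduli of holomorphic functions. Fang and Wang \cite{FW} treat $P$
under doubling--type hypotheses. The problem for general weights is posed at
the end of \cite{RTW} and recorded as open in \cite{Br}. It cannot be reduced
to $P^+$, whose norm is not comparable to that of $P$ (Section \ref{sharp}).
For the Cauchy kernel, with $p=2$ and one measure on the boundary, see
\cite{LSSUW}.

The proof of (i) adapts the rank--one identity of Stroethoff and Zheng
\cite{SZ}, whose argument essentially gives $\cA\lesssim\cN$ for $P$ when $p=2$.
It passes through Vuorinen's quadratic $A_p$ condition \cite{Vu}, and the step
from there to \eqref{M} is in the spirit of Verbitsky \cite{Ve}. A similar
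change of condition at $p=2$ occurs in Luecking's embedding theorem \cite{Lu}.
For (ii) we use shifted dyadic systems as in \cite{PR,APR}, Whitney
decompositions of level sets as in Sawyer \cite{Sa}, and the two--weight
theorem for positive dyadic operators. The new ingredient is a stopping radius
attached to each point. Beyond this radius the kernel may be replaced by its
absolute value. Within it, the cancellation is captured by a square function
estimate valid for every measure.

Section \ref{bg} fixes notation, and Section \ref{dy} contains the dyadic
estimates. Theorem \ref{main} is proved in Section \ref{pf}. Section
\ref{sharp} gives two examples, and Section \ref{end} says what is left open.

\section{Background Information and Notation}\label{bg}

We write $f_Q=\sigma(Q)^{-1}\int_Qf\,d\sigma$, with $f_Q=0$ if $\sigma(Q)=0$, and
\[
\theta(Q)=\sigma(Q)/\ell(Q)^s.
\]
Since $\overline{K(z,w)}=K(w,z)$, the exchange of $(p,\sigma,\omega)$ with
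$(p',\omega,\sigma)$ preserves $\cN,\cA,\cM$ and swaps $\cT$ with $\cT^*$. We
refer to this exchange as \emph{symmetry}.

On $\Bn$ we need only the following fact \cite{HK,RTW}. There are finitely many
countable systems of \emph{dyadic tents} such that two members of one system
are nested or disjoint, every tent lies in a dyadic tent of comparable size,
and every dyadic tent lies in some $T_\zeta$ of comparable size.

On the disc we use the coordinates $z=(1-y)e^{2\pi ix}$ and
$w=(1-y')e^{2\pi ix'}$, with $x,x'\in\mathbb R/\mathbb Z$ and $x=0$ at the origin.
Lipschitz constants refer to these coordinates. We have
\[
|1-z\bar w|\simeq d=d(z,w):=|x-x'|+y+y',\qquad|\nabla_wK(z,w)|\lesssim d^{-s-1}.
\]
For $t=0,1,2$ let $\cD^t$ consist of the boxes over the standard dyadic arcs
rotated by $t/3$ of a turn, and let $\cD=\bigcup_t\cD^t$. The arcs of length
$\ell$ in the three systems have their endpoints at distinct multiples of
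$\ell/3$. So an arc shorter than $\ell/3$ lies in an arc of length $\ell$ from
at least two systems. In particular, any $z,w$ lie in a common $Q\in\cD$ with
$\ell(Q)\simeq d(z,w)$.

Let $\delta=1/32$, and let $\cG$ be the tree of standard dyadic arcs of lengths
$\delta^k$, $k\ge0$. The parent of $I$ in $\cG$ is $\hat I$, with $\hat\T=\T$.
We write $cI$ for the concentric dilate, equal to $\T$ if $c|I|\ge1$, and we
put $B_I=S(2I)$. If $I\ne\T$, at least two of the three systems contain a box
$Q$ with
\begin{equation}\label{cover}
\ell(Q)=16|I|,\qquad S(3I)\subset Q\subset B_{\hat I}.
\end{equation}
We call these boxes the \emph{covers} of $I$. Any two arcs of
$\cG\setminus\{\T\}$ thus have covers in a common system.

In the coordinates $(x,y)$ the boxes of $\cD^t$ are dyadic squares, so the
following result applies to them.

\begin{lemma}[Lacey, Sawyer and Uriarte-Tuero \cite{LSU}; see also \cite{Tr}]
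\label{lsu}
Let $\mu,\nu$ be finite positive Borel measures, and let $L$ have kernel
$\sum_{Q\in\cD^t}\lambda_Q\one_Q(z)\one_Q(w)$ with $\lambda_Q\ge0$. Suppose
$\|L(\one_Q\mu)\|_{L^p(\nu)}^p\lesssim\mu(Q)$ and
$\|L(\one_Q\nu)\|_{L^{p'}(\mu)}^{p'}\lesssim\nu(Q)$ for all $Q\in\cD^t$. Then
$\|L(f\mu)\|_{L^p(\nu)}\lesssim\|f\|_{L^p(\mu)}$.
\end{lemma}

\section{Dyadic Estimates on the Disc}\label{dy}

In this section $n=1$, $s>1$ is not an odd integer, and $\cM+\cT+\cT^*\le1$.
Taking $Q=R$ in \eqref{M} shows that $\cA\le\cM$. Hence every box satisfies
\begin{equation}\label{A}
\omega(Q)\theta(Q)^{p-1}\le\ell(Q)^s,\qquad\omega(Q)\theta(Q)^p\le\sigma(Q).
\end{equation}

\subsection{The stopping radius}
If $y,y'<\epsilon d$ and $d\le\epsilon$, then
$1-z\bar w=-2\pi i(x-x')(1+O(\epsilon))$, and so
\begin{equation}\label{sign}
\operatorname{Re}K(z,w)=\big(\cos(\pi s/2)+O(\epsilon)\big)|K(z,w)|.
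\end{equation}
Since $\cos(\pi s/2)\ne0$, we can fix $\epsilon=\epsilon(s)\in(0,1/4)$ so that
the error is at most $\frac12|\cos(\pi s/2)|$.

For $z\in\D$ let $I_k\in\cG$ be the arc of length $\delta^k$ containing $x$.
Let $N=N(z)$ be the largest $k\ge0$ with $\epsilon\delta^k\ge2y$, or $0$ if
there is none. Then $y\le\delta^N\lesssim y$. Suppressing $z$, we write
\[
B_k=B_{I_k},\qquad\theta_k=\theta(B_k),\qquad\Theta_k=\sum_{i=k}^N\theta_i
\qquad(0\le k\le N).
\]
We have $d(z,w)\lesssim\delta^k$ for $w\in B_k$, and $d(z,w)>\delta^k/2$ for
$w\notin B_k$. Consequently
\begin{equation}\label{size}
|K(z,w)|\one_{B_k}(w)\simeq\sum_{i=k}^N\delta^{-is}\one_{B_i}(w),\qquad
K^+(\one_{B_k}\sigma)(z)\simeq\Theta_k.
\end{equation}

\begin{lemma}\label{H}
For each box $R$ there is a function $H_R\ge0$ with
$\int_RH_R^p\,d\omega\lesssim\sigma(R)$ such that
$K^+(\one_R\sigma)(z)\lesssim H_R(z)+\theta_N$ for all $z$.
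\end{lemma}

\begin{proof}
Let $U(z)$ be the part of the integral $K^+(\one_R\sigma)(z)$ where
$y'\ge\epsilon d$ or $d>\epsilon$. The points $w$ with $y\ge\epsilon d$ lie in
$B_N$ and contribute $O(\theta_N)$. At all other points \eqref{sign} holds. So
the pointwise bound holds with $H_R=|K(\one_R\sigma)|+U$. As $\cT\le1$, it
remains to prove $\int U^p\,d\omega\lesssim\sigma(R)$.

The region $d>\epsilon$ contributes $O(\sigma(R))$ to $U$, and
$\omega(\D)\sigma(R)^p\le\sigma(R)$ by \eqref{A}. The rest of $U$ is at most a
multiple of $\sum_{Q\in\cD}\lambda_Q\one_Q$, where, for a small $c>0$,
\[
\lambda_Q=\ell(Q)^{-s}\sigma(\{w\in Q\cap R:y'\ge c\,\ell(Q)\}).
\]
These sets have bounded overlap, so $\sum_Q\lambda_Q\ell(Q)^s\lesssim\sigma(R)$.
Also $\omega(Q)\lambda_Q^{p-1}\le\ell(Q)^s$.

Fix $t$, and let $\mathcal Q_j=\{Q\in\cD^t:2^j<\lambda_Q\le2^{j+1}\}$. For
$i\ge0$ let $E_{i,j}$ be the union of the boxes of $\mathcal Q_j$ with exactly
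$i$ strict ancestors in $\mathcal Q_j$. Those inside a maximal
$Q\in\mathcal Q_j$ have disjoint bases and size at most $2^{-i}\ell(Q)$. The
$s$-th powers of their sizes therefore sum to at most $2^{-i(s-1)}\ell(Q)^s$,
and
\[
2^{jp}\omega(E_{i,j})\le2^{-i(s-1)}\sum_{Q\in\mathcal Q_j}\lambda_Q\ell(Q)^s.
\]
Now $\sum_{Q\in\cD^t}\lambda_Q\one_Q\le2\sum_i\sum_j2^j\one_{E_{i,j}}$, and
$(\sum_j2^j\one_{E_{i,j}})^p\lesssim\sum_j2^{jp}\one_{E_{i,j}}$. Since $s>1$,
Minkowski's inequality in $i$ finishes the proof.
\end{proof}

By the lemma and \eqref{size}, there is a constant $C_0\ge1$ with
$\Theta_k\le C_0(H_{B_k}(z)+\theta_N)$. Let $\kappa=\kappa(z)\le N$ be the least
$k\ge0$ with $\Theta_k\le2C_0\theta_N$. Then
\begin{equation}\label{stop}
\Theta_k\lesssim H_{B_k}(z)\quad(k<\kappa),\qquad\quad
\Theta_k\le2C_0\theta_N\quad(\kappa\le k\le N).
\end{equation}
Put $E_z=B_\kappa$ and $r(z)=\delta^\kappa$. Define $E^*_w$ and $r^*(w)$ by
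symmetry.

\subsection{Level sets}
Fix a nonzero $f\in L^p(\sigma)$. The maximal function
$Mf=\sup_{Q\in\cD}|f|_Q\one_Q$ satisfies the usual weak $(1,1)$ and strong
$(p,p)$ bounds with respect to $\sigma$. Let $\Omega_j=\{Mf>2^j\}$ and
\[
\pi_j=2^{jp}\sigma(\Omega_j)+2^{j(p-1)}\int_{\Omega_j}|f|\,d\sigma,
\qquad\text{so that}\qquad\sum_{j\in\mathbb Z}\pi_j\lesssim\|f\|_{L^p(\sigma)}^p.
\]
The \emph{level} $\lev I$ of $I\in\cG$ is the largest $j$ with
$S(3I)\subset\Omega_j$. It exists because $Mf$ is finite at every point and
bounded away from zero, and it does not decrease as we descend the tree.
By definition,
\begin{equation}\label{avg}
|f|_Q\le2^{1+\lev I}\qquad\text{whenever }S(3I)\subset Q\in\cD.
\end{equation}

Let $\cV_j$ be the family of maximal arcs of level at least $j$. The boxes
$B_V$, $V\in\cV_j$, lie in $\Omega_j$ and have bounded overlap. Indeed, if
$B_V$ met $B_W$ and $|W|\le\delta^2|V|$, then $S(3\hat W)\subset S(3V)$, and $W$
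would not be maximal.

For $z\in\D$ put $F_k=\delta^{-ks}\int_{B_k}|f|\,d\sigma$. By \eqref{A},
$\|F_0\|_{L^p(\omega)}\le\|f\|_{L^p(\sigma)}$. By \eqref{cover} and
\eqref{avg},
\begin{equation}\label{F}
F_k\lesssim2^{\lev I_k}\theta_{k-1},\qquad\text{where }\theta_{-1}=\theta_0.
\end{equation}
Let $v_j=v_j(z)$ be the least $k$ with $\lev I_k\ge j$, or $\infty$ if there is
none. Define
\[
G_j(z)=\one_{\{v_j<\kappa\}}\sum_{k\le N:\ \lev I_k=j}F_k.
\]

\begin{lemma}\label{G}
For every $j$ we have $\int G_j^p\,d\omega\lesssim\pi_j$.
\end{lemma}

\begin{proof}
Suppose $G_j(z)\ne0$. Then $V=I_{v_j}\in\cV_j$ has level exactly $j$, and
$z\in B_V$. By \eqref{F} and \eqref{stop}, the terms with $k>v_j$ sum to at
most $C2^j\Theta_{v_j}\lesssim2^jH_{B_V}(z)$. The $p$-th power of this has
integral $O(2^{jp}\sigma(B_V))$ over $B_V$. The term $k=v_j$ is a constant
$F_V$ depending only on $V$, and \eqref{F} and \eqref{A} give
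\[
\omega(B_V)F_V^p\lesssim\omega(B_{\hat V})\big(2^j\theta(B_{\hat V})\big)^{p-1}F_V
\lesssim2^{j(p-1)}\int_{B_V}|f|\,d\sigma.
\]
Now sum over $V\in\cV_j$.
\end{proof}

\subsection{A square function estimate}
In this subsection all boxes belong to one system $\cD^t$. Fix a box $R$ and
$\alpha>0$. Let $\cP$ consist of the boxes $P\subset R$ such that $\sigma(P)>0$
and $|f|_Q\le\alpha$ whenever $P\subset Q\subset R$. For $P\in\cP$ set
\begin{gather*}
o(P)=\sup\Big\{\frac1{\sigma(P)}\Big|\int_P\psi\,(f-f_P)\,d\sigma\Big|:
|\psi|\le1,\ \operatorname{Lip}\psi\le\frac1{\ell(P)}\Big\},\\
\Gamma(P)=\sum_{P\subset Q\subset R}\theta(Q),\qquad
g(P)=\frac1{\Gamma(P)}\sum_{P\subset Q\subset R}\theta(Q)\big(o(Q)+|f_Q-f_P|\big).
\end{gather*}

\begin{lemma}\label{sq}
We have $g(P)\le4\alpha$ and
\[
\sum_{P\in\cP}\sigma(P)\frac{\theta(P)}{\Gamma(P)}\,g(P)^2\lesssim\alpha^2\sigma(R).
\]
\end{lemma}

\begin{proof}
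The first claim is clear. For $Q\in\cP$ let $\ch Q$ be the set of its children
that belong to $\cP$, and let $L_Q$ be $Q$ with these children removed. Put
\[
\nu_Q=\int_{L_Q}(|f|+\alpha)\,d\sigma,\qquad
D_Q=\sum_{P\in\ch Q}\sigma(P)|f_P-f_Q|^2.
\]
Then $\nu_Q\le2\alpha\sigma(Q)$, and $\sum_Q\nu_Q\le2\alpha\sigma(R)$ because the
$L_Q$ are disjoint. Moreover
$\sum_{P\in\ch Q}\sigma(P)(f_P-f_Q)=-\int_{L_Q}(f-f_Q)\,d\sigma$ has modulus at
most $\nu_Q$. Expanding the square, we get for $|c|\le\alpha$
\begin{equation}\label{pyth}
\sum_{P\in\ch Q}\sigma(P)|f_P-c|^2=\sigma(Q)|f_Q-c|^2+D_Q+O(\alpha\nu_Q).
\end{equation}
Take $c=0$ and sum over any finite number of generations. The sum telescopes,
and we obtain $\sum_QD_Q\lesssim\alpha^2\sigma(R)$.

By Jensen's inequality, $g(P)^2\le2X(P)+2Y(P)$, where
\[
X(P)=\sum_{P\subset Q\subset R}\frac{\theta(Q)}{\Gamma(P)}\,o(Q)^2,\qquad
Y(P)=\sum_{P\subset Q\subset R}\frac{\theta(Q)}{\Gamma(P)}\,|f_Q-f_P|^2.
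\]
To treat $Y$, average \eqref{pyth} over $c=f_{Q'}$, $Q\subset Q'\subset R$, with
weights $\theta(Q')/\Gamma(Q)$. This gives
\[
\sum_{P\in\ch Q}\sigma(P)\frac{\Gamma(P)}{\Gamma(Q)}Y(P)
=\sigma(Q)Y(Q)+D_Q+O(\alpha\nu_Q).
\]
Here $\Gamma(P)/\Gamma(Q)\ge1+\theta(P)/\Gamma(P)$, and $Y(R)=0$. Telescoping
again, we find
$\sum_P\sigma(P)\theta(P)\Gamma(P)^{-1}Y(P)\lesssim\alpha^2\sigma(R)$.

To treat $X$, note that $\theta(P)/\Gamma(P)^2\le1/\Gamma(Q)-1/\Gamma(P)$ for
$P\in\ch Q$. Hence $\sum_{P\subset Q}\theta(P)\Gamma(P)^{-2}\one_P\le2/\Gamma(Q)$
pointwise, and
\[
\sum_{P\in\cP}\sigma(P)\frac{\theta(P)}{\Gamma(P)}X(P)
\le2\sum_{Q\in\cP}\sigma(Q)\,o(Q)^2.
\]
Write $(f-f_Q)\one_Q=\sum_{P\in\cP,\,P\subset Q}h_P$, where
\[
h_P=(f-f_P)\one_{L_P}+\sum_{P'\in\ch P}(f_{P'}-f_P)\one_{P'}.
\]
Summed by generations, the series converges in $L^1(\sigma)$, because
$\int_{\{y\le\eta\}}|f|\,d\sigma\to0$ as $\eta\to0$. Each $h_P$ is supported in
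$P$, has integral zero, and satisfies
$\|h_P\|_{L^1(\sigma)}^2\lesssim\sigma(P)(\alpha\nu_P+D_P)$. Therefore
\[
\sigma(Q)\,o(Q)\lesssim\sum_{P\subset Q}\frac{\ell(P)}{\ell(Q)}\,
\sigma(P)^{1/2}(\alpha\nu_P+D_P)^{1/2}.
\]
Since $\sum_{P\subset Q}\sigma(P)\ell(P)/\ell(Q)\le2\sigma(Q)$, the
Cauchy--Schwarz inequality gives
\[
\sum_Q\sigma(Q)\,o(Q)^2\lesssim\sum_Q\sum_{P\subset Q}\frac{\ell(P)}{\ell(Q)}
(\alpha\nu_P+D_P)\lesssim\alpha^2\sigma(R).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf}

\subsection{Proof of the Lower Bound}
Here $n$ is arbitrary. Clearly $\cT,\cT^*\le\cN$, and $\cA\le\cM$ follows by
taking $Q=R$ in \eqref{M}. We must show that $\cM\lesssim\cN$.

Let $\varphi_\zeta$ be the involution of $\Bn$ exchanging $\zeta$ and $0$. The
standard formula for $1-\varphi_\zeta(z)\overline{\varphi_\zeta(w)}$
\cite[Chapter 1]{Zhu} gives
\begin{equation}\label{rank}
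\big(1-\varphi_\zeta(z)\overline{\varphi_\zeta(w)}\big)^sK(z,w)
=(1-|\zeta|^2)^sK(z,\zeta)K(\zeta,w).
\end{equation}
The branches agree everywhere because they agree at $z=w=\zeta$. If $d\xi$ is
normalized measure on the sphere, then
\[
(1-z\bar w)^s=\sum_{j\ge0}\gamma_j\int_{\partial\Bn}(z\bar\xi)^j(\xi\bar w)^j\,d\xi,
\qquad\gamma_j=(-1)^j\binom sj\binom{n-1+j}j,
\]
and $\gamma_j=O(j^{n-s-2})$ is summable. So the rank--one operator $R_\zeta$ on
$L^p(\sigma)$ with kernel \eqref{rank} is
\[
R_\zeta f=\sum_j\gamma_j\int_{\partial\Bn}e_{\zeta,j,\xi}\,
K(\overline{e_{\zeta,j,\xi}}\,f\sigma)\,d\xi,\qquad
e_{\zeta,j,\xi}=(\varphi_\zeta\bar\xi)^j.
\]
Since $|e_{\zeta,j,\xi}|\le1$, the inequalities of Minkowski and
Marcinkiewicz--Zygmund show that, for any points $\zeta_i$,
\[
\Big\|\Big(\sum_i|R_{\zeta_i}f_i|^2\Big)^{1/2}\Big\|_{L^p(\omega)}
\lesssim\cN\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_{L^p(\sigma)}.
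\]
Let $Q_i$ be tents or dyadic tents, and choose $T_{\zeta_i}\supset Q_i$ of
comparable size. Then $|K(\cdot,\zeta_i)|\simeq\ell(Q_i)^{-s}$ on $Q_i$. Taking
$f_i=\lambda_i\one_{Q_i}|K(\zeta_i,\cdot)|/K(\zeta_i,\cdot)$ with
$\lambda_i\ge0$, we obtain
\begin{equation}\label{quad}
\Big\|\Big(\sum_i\lambda_i^2\theta(Q_i)^2\one_{Q_i}\Big)^{1/2}\Big\|_{L^p(\omega)}
\lesssim\cN\Big\|\Big(\sum_i\lambda_i^2\one_{Q_i}\Big)^{1/2}\Big\|_{L^p(\sigma)}.
\end{equation}
A single term gives $\cA\lesssim\cN$, which settles $p=2$.

By symmetry we may now assume $p<2$. Take finitely many dyadic tents from one
system, and put
\[
A_Q=\sigma(Q)\omega(Q)\ell(Q)^{-2s},\qquad\Phi=\max_QA_Q\one_Q,\qquad
X=\int\Phi^q\,d\omega<\infty.
\]
Apply \eqref{quad} to the pairs $(m,Q)$, where $m\in\mathbb Z$ and $Q$ is
maximal with $A_Q>2^m$, using $\lambda^2=2^{mq}\omega(Q)/\sigma(Q)$. Then
$\lambda^2\theta(Q)^2>2^{m(q+1)}$, and $(q+1)p/2=q$. With H\"older's inequality
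on the right side of \eqref{quad}, we get
\[
X\lesssim\cN^p\sigma(\Bn)^{1-\frac p2}\Big(\sum_m2^{mq}\omega(\Phi>2^m)\Big)^{\frac p2}
\lesssim\cN^p\sigma(\Bn)^{1-\frac p2}X^{\frac p2}.
\]
Thus $X\lesssim\cN^{2q}\sigma(\Bn)$. Exhaust each system and sum over the
systems. The same bound then holds with the supremum of $A_Q\one_Q$ over all
tents in place of $\Phi$. Finally, replace $\sigma,\omega$ by
$\one_R\sigma,\one_R\omega$, which does not increase $\cN$. This gives
\eqref{M} with $\cM\lesssim\cN$.

\subsection{Proof of the Upper Bound}
All the constants are homogeneous of degree $1/p$ in $\omega$. So we may adopt
the assumptions of Section \ref{dy} and prove that $\cN\lesssim1$. Split the
kernel according to
\begin{equation}\label{split}
1=\one_{\{w\notin E_z,\ z\notin E^*_w\}}-\one_{\{w\in E_z,\ z\in E_w^*\}}
+\one_{\{w\in E_z\}}+\one_{\{z\in E_w^*\}}.
\end{equation}
We bound the first two pieces with $|K|$ in place of $K$. The third is treated
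in Steps 3 and 4, and the fourth then follows by symmetry.

\medskip\noindent\emph{Step 1: $w\notin E_z$ and $z\notin E_w^*$.}
We claim that every Borel set $E$ satisfies
\begin{equation}\label{restr}
\int\Big(\int_E\frac{d\sigma(w)}{(r(z)+d(z,w))^s}\Big)^pd\omega(z)\lesssim\sigma(E).
\end{equation}
Take $f=\one_E$. Since $F_k\lesssim F_{k-1}$, the inner integral is at most a
multiple of
\[
\sum_{k\le\kappa}F_k\lesssim F_0+\sum_{k<\kappa}F_k\le F_0+\sum_jG_j.
\]
For this $f$ we have $\pi_j=0$ when $j\ge0$, and
$\pi_j\lesssim2^{j(p-1)}\sigma(E)$ by the weak $(1,1)$ bound. So Lemma \ref{G}
gives \eqref{restr}.

For $Q\in\cD$ put $X_Q=\{z\in Q:r(z)\le\ell(Q)\}$ and
$Y_Q=\{w\in Q:r^*(w)\le\ell(Q)\}$. Then
\[
L^t(z,w):=\sum_{Q\in\cD^t}\ell(Q)^{-s}\one_{X_Q}(z)\one_{Y_Q}(w)
\lesssim\big(r(z)+r^*(w)+d(z,w)\big)^{-s}.
\]
For the pairs in this step, $r(z)$ and $r^*(w)$ are less than $2d(z,w)$. Hence
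$z\in X_Q$ and $w\in Y_Q$ for some $Q\in\cD$ with $\ell(Q)\lesssim d(z,w)$, and
$|K|\lesssim\sum_tL^t$.

Since $r(z)\ge y$, the set $X_Q$ is the preimage of $Q$ under
$(x,y)\mapsto(x,r(z))$. Likewise $Y_Q$ is the preimage of $Q$ under
$(x',y')\mapsto(x',r^*(w))$. Let $\nu$ and $\mu$ be the images of $\omega$ and
$\sigma$ under these two maps. The hypotheses of Lemma \ref{lsu}, with
$\lambda_Q=\ell(Q)^{-s}$, follow from \eqref{restr} for $E=Y_Q$ and from its
symmetric version for $E=X_Q$. The image of $f\sigma$ is $\tilde f\mu$ with
$\|\tilde f\|_{L^p(\mu)}\le\|f\|_{L^p(\sigma)}$. So each $L^t$ defines an operator
from $L^p(\sigma)$ to $L^p(\omega)$ of norm $O(1)$.

\medskip\noindent\emph{Step 2: $w\in E_z$ and $z\in E_w^*$.}
For such a pair, let $N-i\ge\kappa$ be the largest $k\le N$ with $w\in B_k$.
Define $j\ge0$ in the same way with $z$ and $w$ exchanged. Then
$y\simeq\delta^id$ and $y'\simeq\delta^jd$. Let $K_{i,j}$ be $|K|$ restricted to
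the pairs with given $i,j$. For $f\ge0$ and $I=I_{N-i}$, H\"older's inequality
gives
\[
K_{i,j}(f\sigma)(z)^p\lesssim|I|^{-s}\theta(B_I)^{p-1}
\int_{\{w\in B_I:\ y'\simeq\delta^j|I|\}}f^p\,d\sigma.
\]
Fix $I$. By \eqref{stop}, the points $z$ with $I_{N-i}=I$ and $N-i\ge\kappa$ lie
in boxes $B_J$ with $J\subset I$, $|J|=\delta^i|I|$ and
$\theta(B_I)\lesssim\theta(B_J)$. There are at most $\delta^{-i}$ such arcs $J$,
and each satisfies $\omega(B_J)\theta(B_I)^{p-1}\lesssim\delta^{is}|I|^s$ by
\eqref{A}. The domains of integration above have bounded overlap as $I$ varies.
Hence $K_{i,j}$ has norm $O(\delta^{i(s-1)/p})$. By symmetry its norm is also
$O(\delta^{j(s-1)/p'})$. The geometric mean of these bounds is summable over
$i,j\ge0$.

\medskip\noindent\emph{Step 3: $w\in E_z$, reduction to a single level.}
Fix $f$ and let $K_1(z)=K(f\one_{E_z}\sigma)(z)$. The function
$G=F_0+\sup_jG_j$ satisfies $\|G\|_{L^p(\omega)}\lesssim\|f\|_{L^p(\sigma)}$ by
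Lemma \ref{G}. To each $z$ attach
\[
m=\lev I_N,\qquad v=v_m,\qquad V=I_v\in\cV_m.
\]
If $v<\kappa$, then $|K_1|\lesssim\sum_{k=\kappa}^NF_k\le G_m\le G$ by
\eqref{size}. If $\theta_N=0$, then $K_1=0$ by \eqref{stop}. From now on we
assume $v\ge\kappa$ and $\theta_N>0$.

For $k\ge1$ choose $\chi_k$ with $\one_{B_k}\le\chi_k\le\one_{S(3I_k)}$ and
$\operatorname{Lip}\chi_k\lesssim\delta^{-k}$. By \eqref{size},
\begin{equation}\label{red}
|K_1(z)|\lesssim\sum_{k=\kappa}^vF_k+\one_{\{v<N\}}\,|K(f\chi_{v+1}\sigma)(z)|.
\end{equation}
We estimate the sum here and the last term in Step 4.

First, $F_\kappa\lesssim G$, because either $\kappa=0$ or
$F_\kappa\lesssim F_{\kappa-1}\le G$. Group the terms with $\kappa<k\le v$ by
$j=\lev I_k\le m$. A group with $v_j<\kappa$ must have $j=\lev I_{\kappa-1}$. So
there is at most one such group, and it contributes at most $G$. By \eqref{F}
and \eqref{stop}, a group with $v_j\ge\kappa$ contributes $O(2^j\tau)$, where
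\[
\tau=\sum_{k=\max(v_j-1,\kappa)}^v\theta_k\le2C_0\theta_N.
\]
This sum starts at $v_j-1$ or at $v_j$. Thus $\tau$ takes at most two values
once $j$ and $V$ are given.

For any fixed $\tau>0$ and $V\in\cG$ we have
\begin{equation}\label{weak}
\tau^p\,\omega(\{z:I_N\subset V,\ 2C_0\theta_N\ge\tau\})\lesssim\sigma(B_V).
\end{equation}
To see this, go through the arcs $I_N$ of the points in this set in order of
decreasing length, and select a maximal family of arcs $J$ for which the $2J$
are disjoint. The boxes $S(9J)$ cover the set. By \eqref{A},
$\tau^p\omega(S(9J))\lesssim\theta(B_J)^p\omega(S(9J))\lesssim\sigma(B_J)$. The
$B_J$ are disjoint subsets of $B_V$, so \eqref{weak} follows.

By \eqref{weak}, for each $i\ge0$ the groups with $v_j\ge\kappa$ and $j=m-i$
define a function whose $p$-th power has integral at most
\[
C\sum_m\sum_{V\in\cV_m}2^{(m-i)p}\sigma(B_V)\lesssim2^{-ip}\|f\|^p_{L^p(\sigma)}.
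\]
Summing the norms over $i$ disposes of the sum in \eqref{red}.

\medskip\noindent\emph{Step 4: the estimate on a single level.}
Fix $m$ and $V\in\cV_m$. Let $Z$ be the set of points with these data for which
$\kappa\le v<N$ and $\theta_N>0$. It remains to prove
\begin{equation}\label{local}
\int_Z|K(f\chi_{v+1}\sigma)(z)|^p\,d\omega(z)\lesssim2^{mp}\sigma(B_V),
\end{equation}
since the right sides sum to $O(\|f\|^p_{L^p(\sigma)})$. Membership in $Z$
depends only on the arc $I_N$. So $Z$ is the disjoint union of the sets
$Z_I=\{z:I_N=I\}\subset B_I$ over a family $\mathcal I$ of arcs $I\subsetneq V$.

Let $z\in Z_I$. Choose a cover $P_0$ of $I$ and put $c=f_{P_0}$. Then
$|c|\le2^{m+1}$ by \eqref{avg}. As $\one_{B_V}-\chi_{v+1}$ is supported in
$B_v\setminus B_{v+1}$,
\[
|cK(\chi_{v+1}\sigma)(z)|\lesssim2^m\big(|K(\one_{B_V}\sigma)(z)|+\theta(B_V)\big).
\]
This term obeys \eqref{local}, by $\cT\le1$ and \eqref{A}. We may therefore
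replace $f$ by $f-c$ on the left of \eqref{local}.

Let $P$ be any cover of $I$, so that $B_N\subset P\subset B_{N-1}\subset B_V$.
Let $R$ be the largest box in the system of $P$ with $P\subset R\subset B_V$. By
\eqref{avg}, $P$ belongs to the family $\cP$ of Lemma \ref{sq} for this $R$ and
$\alpha=2^{m+1}$. Since $z\in P$ and $v\ge\kappa$, \eqref{size} and
\eqref{stop} give
\begin{equation}\label{comp}
\theta_N\lesssim\theta(P)\le\Gamma(P)\lesssim K^+(\one_{B_V}\sigma)(z)
\lesssim\theta_N.
\end{equation}
In particular $\sigma(P)\simeq\sigma(P_0)\simeq\int\chi_N\,d\sigma$. From
\[
(f_P-c)\int\chi_N\,d\sigma=\int\chi_N(f-f_{P_0})\,d\sigma-\int\chi_N(f-f_P)\,d\sigma
\]
and \eqref{comp} we deduce
\begin{equation}\label{switch}
|f_P-c|\lesssim o(P)+o(P_0)\lesssim g_I,\qquad\text{where}\quad
g_I=\sum_{P'\text{ a cover of }I}g(P').
\end{equation}

Write $\chi_{v+1}=\sum_{k=v+1}^N\phi_k$, with $\phi_k=\chi_k-\chi_{k+1}$ for
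$k<N$ and $\phi_N=\chi_N$. We have $d(z,\cdot)\simeq\delta^k$ wherever
$\phi_k\neq0$. So $K(z,\cdot)\phi_k$ vanishes off $S(3I_k)$, is
$O(\delta^{-ks})$, and has Lipschitz constant $O(\delta^{-k(s+1)})$. For each
$k$ choose covers $Q$ of $I_k$ and $P$ of $I$ in a common system. Then
$P\subset Q\subset B_V$, and
\[
|K((f-c)\phi_k\sigma)(z)|\lesssim\theta(Q)\big(o(Q)+|f_Q-f_P|+|f_P-c|\big).
\]
Different $k$ give different $Q$. Summing over $k$ and using \eqref{comp} and
\eqref{switch}, we get
\[
|K((f-c)\chi_{v+1}\sigma)(z)|\lesssim\theta(B_I)\,g_I.
\]

In each system the maximal boxes $R\subset B_V$ are disjoint, and a box is a
cover of at most $16$ arcs. So Lemma \ref{sq} and \eqref{comp} yield
\begin{equation}\label{gI}
g_I\lesssim2^m,\qquad\sum_{I\in\mathcal I}\sigma(B_I)g_I^2\lesssim2^{2m}\sigma(B_V).
\end{equation}
We must bound $\sum_{I\in\mathcal I}\omega(Z_I)\theta(B_I)^pg_I^p$. If $p\ge2$,
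then by \eqref{A} and \eqref{gI} it is at most
$\sum_I\sigma(B_I)g_I^p\lesssim2^{mp}\sigma(B_V)$. If $p<2$, H\"older's
inequality bounds it by
\[
\Big(\sum_I\sigma(B_I)g_I^2\Big)^{\frac p2}
\Big(\sum_I\omega(Z_I)\Big(\frac{\sigma(B_I)\,\omega(Z_I)}{\ell(B_I)^{2s}}\Big)^q
\Big)^{1-\frac p2}.
\]
The $Z_I$ are disjoint and $Z_I\subset B_I\subset B_V$, so the second sum is at
most $\sigma(B_V)$ by \eqref{M}. Together with \eqref{gI} this proves
\eqref{local}, and with it Theorem \ref{main}.\qed

\section{Two Sharp Examples}\label{sharp}

We first show that the exponent $1/p$ in Theorem \ref{onewt} is optimal. For
$u_0=(1-|z|^2)^{-(p-1)a}$, both measures $\sigma_0,\omega_0$ in \eqref{dict} are
multiples of $v_{a+b}$. Thus $[u_0]\simeq1$, and $S^+_{a,b}$ is bounded on
$L^p_b(u_0)$ by \eqref{rtw}. For $\lambda\ge1$ let $u=\lambda u_0$ on
$\{|z|<1/2\}$ and $u=u_0$ elsewhere. Then $\sigma\le\sigma_0$ and
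$\omega\le\lambda\omega_0$, so $\|S^+_{a,b}\|\lesssim\lambda^{1/p}$. The tent
$\Bn$ shows that $[u]\gtrsim\lambda$. Hence
\[
\|S_{a,b}\|\simeq\|S_{a,b}^+\|\simeq[u]^{1/p}\simeq\lambda^{1/p}.
\]

Next let $n=1$, $a=b=0$ and $1<p\le2$. For $0<\eta<1/2$ take $u=y^\beta$ with
$\beta=(p-1)(1-\eta)$, so that $d\sigma=y^{\eta-1}dv_0$. A box $R$ of size $\ell$
has $\sigma(R)\simeq\ell^{1+\eta}/\eta$ and $\omega(R)\simeq\ell^{2+\beta}$. For
$p<2$ the integrand in \eqref{M} is comparable to $\eta^{-q}y^{-p(1-\eta)}$. It
follows that
\[
\cA\simeq\eta^{-1/p'},\qquad\cM\simeq\eta^{-1/2}.
\]
With $\xi=\zeta e^{-it}$ and $|\zeta|<1$, the function
$t+i(1-\xi)^{-1}-i\log(1-\xi)$ is a primitive in $t$ of $(1-\xi)^{-2}$. So if
$e_1,e_2$ are the endpoints of the base of $R$, then
\[
|K(\one_R\sigma)(z)|\lesssim\eta^{-1}\ell^\eta\big(|z-e_1|^{-1}+|z-e_2|^{-1}\big),
\qquad\int_R|K(\one_R\sigma)|^p\,d\omega\lesssim\eta^{-p}\ell^{1+\eta}.
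\]
Also $K^+(\one_R\omega)\lesssim\ell^\beta$ on $R$, and
$\ell^{\beta p'}\sigma(R)\simeq\omega(R)/\eta$. Thus
$\cT+\cT^*\lesssim\eta^{-1/p'}$, and Theorem \ref{main} gives
\[
\|P:L^p(u)\to L^p(u)\|\simeq\eta^{-1/2}.
\]
For $p<2$ this is much larger than $\cA+\cT+\cT^*$. By symmetry, $\cM$ cannot be
replaced by $\cA$ in Theorem \ref{main}(ii) for any $p\ne2$. On the other hand,
$K^+\sigma\gtrsim y^{\eta-1}/\eta$, so $\|P^+\|\gtrsim\eta^{-1}$. For $p=2$ the
same weights therefore have $\|P\|\simeq[u]^{1/2}$ and $\|P^+\|\simeq[u]$.

\section{Conclusion}\label{end}

The lower bound in \eqref{rtw} now has its optimal exponent for all $n,a,b$ and
$p$. The equivalence in Theorem \ref{main}(ii) has been proved only for $n=1$
and for $s$ not an odd integer. Both restrictions come from \eqref{sign}. For
odd $s$ the kernel has opposite signs on the two sides of a boundary point. For
$n\ge2$ its argument varies continuously with the direction along the sphere.
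We do not know whether $\cN\lesssim\cM+\cT+\cT^*$ in these cases.

\end{document}
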